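# The asymptotic diameter of lattice polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let δ(d,k) be the largest graph diameter of a polytope with vertices in {0,…,k}^d. For every fixed d ≥ 2 we prove that δ(d,k) ~ λ_d k^{d/(d+1)}. We identify λ_d as an extremal quantity of affine differential geometry and show that λ_d = Θ(d). For d ≥ 3, the best previous upper bounds were linear in k. We also disprove, in every dimension d ≥ 3, the conjecture of Deza, Manoussakis and Onn that δ(d,k) is always attained by a zonotope.

## 1. Introduction

### Previous results

Naddef [17] proved δ(d,1) = d, and Kleinschmidt and Onn [16] proved δ(d,k) ≤ kd. After an improvement by Del Pia and Michini [8], the best upper bound is due to Deza and Pournin [11]:

$$\delta(d,k)\le kd-\lceil 2d/3\rceil-(k-3)\qquad(k\ge3).$$

See [3] for a recent account. The best lower bounds come from lattice zonotopes, whose largest diameter δ_z(d,k) in [0,k]^d is known exactly [12]. For fixed d, Deza, Pournin and Sukegawa [13] proved

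$$\delta_z(d,k)\sim z_d\,k^{d/(d+1)},\qquad z_d^{\,d+1}=\frac{2^{d-1}(d+1)^d}{d!\,\zeta(d)}. \tag{1}$$

The growth of δ(d,k) in k was known only in the plane [1, 19]. For each d ≥ 3 the exponent was only known to lie between d/(d+1) and 1.

Deza, Manoussakis and Onn [10] conjectured that δ(d,k) = δ_z(d,k) for all d and k, and in particular that δ(d,k) ≤ ⌊(k+1)d/2⌋. The values computed so far support this conjecture [6, 9].

### New results

Throughout, d ≥ 2, α = d/(d+1) and ζ = ζ(d). The unit sphere and unit ball of ℝ^d are S and 𝔹, and ω_j is the volume of the j-dimensional unit ball.

Call a convex body K *smooth* if its support function h is C^∞ away from 0 and, for each c ∈ S, the restriction H(c) of ∇²h(c) to c^⊥ is positive definite. Such a body defines a Riemannian metric on S by

$$|v|_K^2=(\det H(c))^{1/(d+1)}\;v\cdot H(c)v\qquad(v\in c^\perp). \tag{2}$$

Under the Gauss map this is Blaschke's affine metric on ∂K: the second fundamental form divided by the (d+1)-st root of the Gauss curvature. Let adiam K be the diameter of this metric. For a convex body Ω put

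$$A(\Omega)=\sup\{\operatorname{adiam}K:\ K\subseteq\Omega\text{ smooth}\}.$$

Then A is monotone and translation invariant, and A(tΩ) = t^α A(Ω). Define κ_d > 0 by

$$\kappa_d^{\,d+1}=\frac{\omega_{d-1}(d+1)^d}{(d+2)^{(d+2)/2}\,\zeta}. \tag{3}$$

Let δ(kΩ) be the largest diameter of a lattice polytope contained in kΩ.

**Theorem 1.** For every convex body Ω ⊂ ℝ^d we have 0 < A(Ω) < ∞ and

$$\lim_{k\to\infty}\frac{\delta(k\Omega)}{k^{d/(d+1)}}=\kappa_d\,A(\Omega).$$

In particular, δ(d,k) ~ λ_d k^{d/(d+1)} with λ_d = κ_d A([0,1]^d).

For d = 2, adiam K is half the affine perimeter and κ_2 = 3/(2π)^{2/3}. In that case Theorem 1 is the theorem of Bárány and Prodromou [2]. It is new for d ≥ 3.

**Theorem 2.**

(a) For every d ≥ 3 we have λ_d > z_d. Hence δ(d,k) > δ_z(d,k) for all sufficiently large k.

(b) There is an absolute constant C with d/C ≤ λ_d ≤ Cd. Since z_d → 2e, zonotopes miss the maximum by a factor of order d.

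**Theorem 3.** There is an absolute constant C such that, for all d ≥ 2 and k ≥ 1,

$$\delta(d,k)\le C\,d\sqrt{\log d}\;k^{d/(d+1)}.$$

If k ≥ (5d^d)^{d+1}, the factor √(log d) can be omitted.

Theorem 3 implies the conjectured inequality δ(d,k) ≤ ⌊(k+1)d/2⌋ for k ≥ (4C² log d)^{(d+1)/2}. We do not decide this inequality for smaller k. Nor do we evaluate A([0,1]^d) in closed form for d ≥ 3.

### Method

We start from the idea of Black, De Loera, Kafer and Sanità [5]. They follow a shadow path and bound its length by the range of the auxiliary objective, which gains at least 1 in each step. Their Ordered Shadow rule also sorts the steps into geometrically separated scales.

We show that, for a Gaussian auxiliary objective, all but O_d(k^α) steps gain at least k^{1/(d+1)} in expectation. The exceptional steps are counted scale by scale. Random auxiliary objectives have been used in [4, 7, 15]; for lattice polytopes, [4] obtains the bound O(kd). The subset-sum argument in Lemma 5(b) is in the spirit of a lemma of Goemans (see [18]).

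The shadow estimate also gives the compactness needed for the sharp constant. For the matching lower bound we take the convex hull of many small zonotopes placed along the boundary of a smooth body.

## 2. Preliminaries

Put M = k^{1/(d+1)}, so that k = M^{d+1} and k^α = M^d. Let ℙ be the set of primitive vectors of ℤ^d. Möbius inversion gives the standard estimate

$$|\mathbb P\cap MU|=M^d\big(\operatorname{vol}(U)/\zeta+o(1)\big)\qquad(M\to\infty), \tag{4}$$

uniformly over convex subsets U of a fixed ball (cf. [14]). Consequently M^{-d} Σ_{g∈ℙ} f(g/M) → ζ^{-1}∫f for every compactly supported Riemann integrable f.

Let P be a polytope with support function h_P. For generic c, let x(c) be the vertex maximizing c, so that ∇h_P = x almost everywhere. For an edge [x,x′] we write e = x′ − x. Its normal cone N_e is a (d−1)-dimensional cone in e^⊥, and σ_e denotes (d−1)-dimensional Lebesgue measure on N_e.

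The map c ↦ x(c) is piecewise constant and jumps by e across N_e. So for any function D on the vertices we have, as distributions,

$$\nabla^2h_P=\sum_e\frac{ee^{\mathsf T}}{|e|}\,\sigma_e,\qquad \nabla(D\circ x)=\sum_e\big(D(x')-D(x)\big)\frac e{|e|}\,\sigma_e. \tag{5}$$

## 3. Short shadow paths

In this section C denotes absolute constants. Let P ⊆ [0,k]^d be a lattice polytope and u a vertex. Let a be a unit vector maximized over P only at u, and let X be a standard Gaussian vector.

Almost surely the ray X + sa, s ≥ 0, starts inside a full-dimensional normal cone, avoids all cones of dimension at most d−2, and crosses the cones N_e transversally. It therefore traces an edge path from x(X) to u. This is the shadow path with auxiliary objective −X.

Let e_1,…,e_N be its edge vectors, crossed at times s_1 < … < s_N. Then a·e_j > 0 and (X + s_j a)·e_j = 0. The *gain* of step j is

$$t_j=-X\cdot e_j=s_j\,(a\cdot e_j)>0.$$

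The vectors e_j are distinct, because e_j determines s_j.

**Lemma 4.** For every T > 0,

$$\mathbb E\sum_j t_j\le kd,\qquad \mathbb E\sum_{j:\,s_j\le T}\frac{|e_j|^2}{a\cdot e_j}\le kdT.$$

*Proof.* We have 𝔼h_P(X) ≤ k Σ_i 𝔼|X_i| ≤ kd. The first sum telescopes to h_P(X) − X·u, which gives the first bound.

Let φ be the Gaussian density. The substitution X = c − sa with c ∈ N_e has Jacobian |a·e|/|e|. So the ray crosses N_e at time s with density (|a·e|/|e|) ∫φ(c−sa) dσ_e(c). The second expectation is therefore at most

$$\int_0^T\sum_e|e|\int\varphi(c-sa)\,d\sigma_e(c)\,ds.$$

By (5), Σ_e |e|σ_e is the Laplacian of h_P. Integrating by parts, the integrand at time s equals 𝔼[X·x(X+sa)]. This is at most 𝔼h_P(X) ≤ kd. ∎

Assume M ≥ 20. For integers i ≥ 0 put

$$R_i=2^i\sqrt d\,M/20,\qquad m_i=2^{-i}(M/2)^d.$$

For ℓ ∈ ℤ, *layer* ℓ is the set {g ∈ ℤ^d : 2^{ℓ−1} < a·g ≤ 2^ℓ}. A layer is *i-rich* if it contains more than m_i vectors of length at most R_i. An i-rich layer is also (i+1)-rich. Let J_i be the number of i-rich layers, which is finite.

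**Lemma 5.**

(a) J_0 = 0.

(b) J_i ≤ Cd(i + log d).

(c) If i ≥ 1 and M ≥ 2^{id+2}, then every i-rich layer ℓ satisfies 2^ℓ > 2^{−id−1}M/√d, and J_i ≤ Cdi.

*Proof.* Let j ∈ {d−1, d}. Since ω_j ≤ (2πe/j)^{j/2} and M ≥ 20, the number of points of ℤ^j of length at most R_i is at most

$$\omega_j\big(R_i+\sqrt j/2\big)^j\le\Big(\sqrt{2\pi e}\,\big(\tfrac{\sqrt2}{20}+\tfrac1{40}\big)2^iM\Big)^j\le(2^iM/2)^j. \tag{6}$$

Taking i = 0 and j = d proves (a).

(b) Suppose J_i ≥ 1. List the i-rich layers as ℓ_0 < ℓ_1 < …, and put b = ⌊(J_i−1)/2⌋. For 1 ≤ j ≤ b choose g_j in layer ℓ_{2j} with |g_j| ≤ R_i. Consider the sums

$$g+\sum_{j\in I}g_j,\qquad I\subseteq\{1,\dots,b\},\quad g\text{ in layer }\ell_0,\quad|g|\le R_i.$$

These sums are distinct. Indeed, let j be the largest index at which two sets I differ. Then a·g_j > 2^{ℓ_{2j}}/2, while the other terms change the value of a by at most Σ_{0≤j′<j} 2^{ℓ_{2j′}} ≤ 2^{ℓ_{2j}}/3.

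All the sums have length at most (b+1)R_i. Hence 2^b m_i ≤ (3(b+1)R_i)^d, and so 2^b ≤ ((b+1)4^i√d)^d. This gives b ≤ Cd(i + log d).

(c) Some coordinate of a has absolute value at least 1/√d. A line in that coordinate direction contains at most 1 + 2^{ℓ−1}√d points of layer ℓ. By (6), an i-rich layer satisfies

$$m_i<(1+2^{\ell-1}\sqrt d)\,(2^iM/2)^{d-1}.$$

Thus 1 + 2^{ℓ−1}√d > 2^{−id−1}M ≥ 2, which gives the stated lower bound on 2^ℓ. Also 2^ℓ < 2R_i. These two bounds leave at most i(d+1) + log₂d + 1 values of ℓ. ∎

The *level* of a nonempty layer is the least i for which it is i-rich. It is finite and at least 1.

Fix θ > 0 and a layer ℓ of level i. Consider the steps with e_j in this layer and t_j ≤ θM. At most m_{i−1} of them have |e_j| ≤ R_{i−1}. Each of the others satisfies

$$s_j\le2^{1-\ell}\theta M,\qquad |e_j|^2/(a\cdot e_j)\ge2^{-\ell}R_{i-1}^2.$$

By Lemma 4, the expected number of steps under consideration is at most

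$$m_{i-1}+\frac{2kd\,\theta M}{R_{i-1}^2}=M^d\big(2^{1-i-d}+3200\,\theta\,4^{-i}\big).$$

Again by Lemma 4, the expected number of steps with t_j > θM is at most dM^d/θ. Therefore

$$\mathbb EN\le M^d\Big(\frac d\theta+\sum_{i\ge1}J_i\big(2^{1-i-d}+3200\,\theta\,4^{-i}\big)\Big). \tag{7}$$

**Proof of Theorem 3.** If M < 20, then δ(d,k) ≤ kd ≤ 20dM^d by [16]. Otherwise, take θ = (log d)^{−1/2} in (7). Lemma 5(b) gives 𝔼N ≤ Cd√(log d) M^d.

If M ≥ 5d^d, then J_i ≤ Cdi for all i ≥ 1, by (c) for i ≤ log₂d and by (b) for larger i. Taking θ = 1 gives 𝔼N ≤ CdM^d.

Finally, join any two vertices through x(X), using the same X for both. The expected length of this walk is at most twice the bound on 𝔼N. ∎

We also need to know that the end of the path is short.

**Lemma 6.** For every d and ε > 0 there are s_* and k_*, independent of P, u and a, such that for k ≥ k_*,

$$\mathbb E\operatorname{dist}\big(u,\;x(X+s_*a)\big)\le\varepsilon M^d.$$

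*Proof.* Fix an integer I ≥ 1. Put θ = 2^I and s_* = 2^{I(d+1)+2}√d, and assume M ≥ max(20, 2^{Id+2}).

A step with s_j ≥ s_* and t_j ≤ θM lies in a layer with 2^ℓ < 2θM/s_* = 2^{−Id−1}M/√d. By Lemma 5(c), this layer has level greater than I. So the expected number of steps after time s_* is bounded by the right side of (7) with the sum restricted to i > I. By Lemma 5(b) this is O_d(I2^{−I})M^d. Take I large. ∎

## 4. An ellipsoid lemma

Write κ = κ_d. Let E be a Euclidean space of dimension d−1 and H a positive definite operator on E. For ξ ∈ E put

$$\|\xi\|_H^2=(\det H)^{-1/(d+1)}\;\xi\cdot H^{-1}\xi.$$

This is the norm dual to (2).

**Lemma 7.** If ‖ξ‖_H ≤ κ, there is a full-dimensional ellipsoid B(ξ,H) ⊂ E with

$$\frac1\zeta\int_{B(\xi,H)}\gamma\,d\gamma=\xi,\qquad\frac1\zeta\int_{B(\xi,H)}\gamma\gamma^{\mathsf T}d\gamma\preceq H.$$

It depends continuously on the data. If ‖ξ‖_H = κ, the second relation is an equality and 0 lies on the boundary of B(ξ,H).

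*Proof.* Put

$$V=\tfrac{d+2}{d+1}\,\kappa^2(\det H)^{1/(d+1)},\qquad\nu=\frac{\xi\cdot H^{-1}\xi}V\le\frac{d+1}{d+2},\qquad Q=H-\frac{\xi\xi^{\mathsf T}}V.$$

Then Q is positive definite and det Q = (1−ν) det H. For t > 0 consider

$$B=\big\{\gamma:\ (\gamma-\xi/V)\cdot Q^{-1}(\gamma-\xi/V)\le t^2(d+1)/V\big\}.$$

By (3), its volume is

$$t^{d-1}\omega_{d-1}\Big(\frac{d+1}V\Big)^{(d-1)/2}\sqrt{\det Q}=t^{d-1}\,\zeta V\sqrt{(d+2)(1-\nu)}.$$

Choose the unique t for which this equals ζV. Then t ≤ 1. The uniform distribution on B has mean ξ/V and covariance t²Q/V. So the two normalized integrals are ξ and ξξ^T/V + t²Q ⪯ H.

If ‖ξ‖_H = κ, then ν = (d+1)/(d+2) and t = 1. Moreover ξ·Q^{−1}ξ/V = ν/(1−ν) = d+1, which says that 0 ∈ ∂B. ∎

We will smooth functions by *averaging over rotations*. This replaces F by c ↦ ∫F(Rc)ϱ(R) dR, where ϱ is a smooth probability density on SO(d) supported near the identity. The average of a bounded measurable function on S is smooth. As the support of ϱ shrinks, the average converges to F in L¹(S), and uniformly if F is continuous.

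## 5. The upper bound in Theorem 1

For some fixed integer b, each kΩ lies in a lattice translate of [0,bk]^d. So L = limsup δ(kΩ)/k^α is finite by Theorem 3. We prove L ≤ κA(Ω).

**Step 1: a limiting distance function.** Along a subsequence, choose lattice polytopes P_k ⊆ kΩ with vertices u_k, u′_k at distance (L + o(1))k^α. Choose unit vectors a_k, a′_k maximized only at these vertices. With x_k the maximizing vertex of P_k, put

$$h_k=h_{P_k}/k,\qquad\Phi_k(c)=k^{-\alpha}\operatorname{dist}(u_k,x_k(c)).$$

The functions Φ_k are uniformly bounded and homogeneous of degree 0. Passing to a further subsequence, we may assume that:

- a_k → a and a′_k → a′;
- h_k → h locally uniformly, where h is the support function of a compact convex subset of Ω;
- Φ_k → Φ weak-* in L^∞, where Φ is homogeneous of degree 0.

Given ε > 0, apply Lemma 6 at u_k and at u′_k. This gives an s_* such that, for large k,

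$$\mathbb E\,\Phi_k(X+s_*a_k)\le\varepsilon,\qquad\mathbb E\,\Phi_k(X+s_*a'_k)\ge L-2\varepsilon.$$

The densities of these Gaussian vectors converge in L¹. So the same inequalities hold for Φ, a and a′. As ε is arbitrary,

$$\operatorname{ess\,sup}\Phi-\operatorname{ess\,inf}\Phi\ge L. \tag{8}$$

**Step 2: a differential inequality.** Fix v ∈ ℝ^d and a positive definite d×d matrix Λ, and put w(γ) = (v·γ − γ·Λγ)_+. We claim that, as distributions on ℝ^d∖{0},

$$v\cdot\nabla\Phi-\operatorname{tr}(\Lambda\nabla^2h)\le\frac1{\zeta|c|}\int_{c^\perp}w(\gamma)\,d\gamma. \tag{9}$$

Orient each edge of P_k so that the distance from u_k increases by 0 or 1 along it. Write e = mg with g ∈ ℙ and m ≥ 1, and put γ = g/M. By (5), the contribution of this edge to v·∇Φ_k − tr(Λ∇²h_k) is at most

$$\frac{(M^{-d}\,v\cdot g-M^{-d-1}\,g\cdot\Lambda g)_+}{|g|}\,\sigma_e=M^{-d}\,\frac{w(\gamma)}{|\gamma|}\,\sigma_e.$$

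The normal cones of edges with the same g have disjoint relative interiors in g^⊥. Hence pairing with a test function χ ≥ 0 gives at most

$$M^{-d}\sum_{\gamma\in\mathbb P/M}\frac{w(\gamma)}{|\gamma|}\int_{\gamma^\perp}\chi(c)\,dc.$$

The summand is bounded, compactly supported and continuous for γ ≠ 0. By (4), this expression tends to

$$\frac1\zeta\int_{\mathbb R^d}\frac{w(\gamma)}{|\gamma|}\int_{\gamma^\perp}\chi(c)\,dc\,d\gamma=\frac1\zeta\int_{\mathbb R^d}\frac{\chi(c)}{|c|}\int_{c^\perp}w(\gamma)\,d\gamma\,dc.$$

The equality holds because both sides are the limit, as t ↓ 0, of (2tζ)^{−1}∬_{|c·γ|≤t} χ(c)w(γ) dc dγ. This proves (9).

**Step 3: smoothing.** Taken over all v and Λ, the inequalities (9) form a rotation-invariant family, and their left sides are linear in (Φ,h). So they remain true when Φ and h are averaged over rotations with the same density. They also remain true when the convex function ε|c| is added to h.

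For every ε > 0 we thus obtain a smooth function Φ̃ and a smooth body K ⊆ Ω + 2ε𝔹 such that (Φ̃, h_K) satisfies (9) pointwise. By (8) we can arrange that max Φ̃ − min Φ̃ ≥ L − ε.

Fix c ∈ S. Put ξ = ∇Φ̃(c) ∈ c^⊥, and let H = H(c) for the body K. We claim that ‖ξ‖_H ≤ κ.

Suppose ξ ≠ 0 and put ξ* = κξ/‖ξ‖_H. Since 0 is on the boundary of the ellipsoid B(ξ*,H), there are v ∈ c^⊥ and a positive definite Λ with

$$B(\xi^*,H)=\{\gamma\in c^\perp:\ \gamma\cdot\Lambda\gamma\le v\cdot\gamma\}.$$

The matrix ∇²h_K(c) equals H on c^⊥ and annihilates c. So by Lemma 7, the right side of (9) at c equals v·ξ* − tr(Λ∇²h_K(c)). This number is positive, so v·ξ* > 0. Now (9) reads v·ξ ≤ v·ξ*, which proves the claim.

Thus Φ̃ is κ-Lipschitz for the metric (2), and

$$L-\varepsilon\le\kappa\operatorname{adiam}K\le\kappa A(\Omega+2\varepsilon\mathbb B).$$

The body Ω + 2ε𝔹 lies in a translate of (1 + O(ε))Ω. Letting ε → 0 gives L ≤ κA(Ω). ∎

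## 6. The lower bound in Theorem 1

Let K be a smooth body in the interior of Ω. Let h be its support function and put y(c) = ∇h(c). Let Φ be a smooth function on S with ‖∇Φ(c)‖_{H(c)} < κ for all c. We prove

$$\liminf_{k\to\infty}\delta(k\Omega)/k^\alpha\ge\max\Phi-\min\Phi. \tag{10}$$

This suffices. Take the distance function of (2) from one end of a diameter, average it over rotations, and multiply by a constant slightly less than κ. This gives admissible functions Φ whose oscillation is arbitrarily close to κ adiam K. Bodies K in the interior of Ω approach the supremum A(Ω), which is clearly positive. So (10) gives liminf δ(kΩ)/k^α ≥ κA(Ω), and Theorem 3 then shows that A(Ω) is finite.

**Step 1: zonoids tangent to K.** Choose τ ∈ (0,1) with ‖∇Φ(c)‖_{τH(c)} ≤ κ for all c ∈ S. For a small r > 0 put

$$B_c=B(\nabla\Phi(c),\tau H(c))\subset c^\perp,\qquad U_c=B_c+[-r,r]\,c.$$

By the formula in Lemma 7, these convex sets depend continuously on c. For z ∈ ℝ^d, let z^{(c)} = −z if c·z ≥ 0, and z^{(c)} = z otherwise. Define

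$$f_c(p)=p\cdot y(c)+\frac1\zeta\int_{U_c}\big(p\cdot z^{(c)}\big)_+\,dz.$$

We claim that, if r is small enough, there is μ > 0 with

$$p\cdot y(c)\le f_c(p)\le h(p)-\mu|p-c|^2\qquad(p,c\in S). \tag{11}$$

The first inequality is clear. For the second, write p = βc + v with v ∈ c^⊥. If β > 0, the integral term in f_c(p) equals

$$\frac1\zeta\int_{B_c}\int_0^r\big(|v\cdot\gamma|-\beta t\big)_+\,dt\,d\gamma\le\frac1{2\beta\zeta}\int_{B_c}(v\cdot\gamma)^2d\gamma\le\frac{\tau\,v\cdot H(c)v}{2\beta}.$$

For p near c, homogeneity and Taylor's formula give, uniformly in c,

$$h(p)-p\cdot y(c)=\frac{v\cdot H(c)v}{2\beta}+O(|v|^3).$$

Since τ < 1, this proves (11) for |p−c| ≤ r_0, where r_0 > 0 does not depend on r. For |p−c| ≥ r_0, the quantity h(p) − p·y(c) has a positive lower bound, because c is the only outer unit normal of K at y(c). The integral term is O(r). So (11) holds for small r.

Fix such an r. From now on, implied constants depend only on K, Φ, τ and r.

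**Step 2: the polytope.** Let ε ∈ (0, r/2) be small. Choose ρ ∈ (0, ε) such that

$$U_a\subseteq U_c+\varepsilon\mathbb B\quad\text{whenever }a,c\in S\text{ and }|a-c|\le3\rho. \tag{12}$$

Put η = ρ/4. Choose a finite set 𝒩 ⊂ S so dense that max_{c∈𝒩} p·y(c) ≥ h(p) − μη²/2 for all p ∈ S. These choices do not depend on k.

For c ∈ 𝒩, let y_c be a lattice point nearest to ky(c). Define

$$Z_c=y_c+\sum_{g\in\mathbb P\cap MU_c}[0,g^{(c)}],\qquad P=\operatorname{conv}\bigcup_{c\in\mathcal N}Z_c.$$

Then P is a lattice polytope. By (4), h_{Z_c}/k → f_c pointwise, and hence uniformly on S by convexity. So for large k, (11) gives P ⊆ kΩ and

$$p\in S,\quad h_{Z_c}(p)=h_P(p)\quad\Longrightarrow\quad|p-c|\le\eta. \tag{13}$$

For each vertex x of P, choose c(x) ∈ 𝒩 with x ∈ Z_{c(x)}. Also choose a unit vector p(x) maximized over P only at x. By (13), every outer unit normal at x is within η of c(x). Adjacent vertices x, x′ share an outer normal, so |p(x) − p(x′)| ≤ 4η = ρ.

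**Step 3: one edge changes few signs.** Let g ∈ ℙ ∩ MU_{c(x)}. The vertex x is the unique maximizer of p(x) on the zonotope Z_{c(x)}, which has a translate of [0,g] as a summand. Hence p(x)·g ≠ 0. Moreover x + g ∈ P if p(x)·g < 0, and x − g ∈ P if p(x)·g > 0.

Now let x, x′ be adjacent, and let g ∈ ℙ lie in both MU_{c(x)} and MU_{c(x′)}. Suppose that p(x)·g < 0 < p(x′)·g. Then x + g and x′ − g lie in P, and their midpoint lies on the edge [x,x′]. So both points lie on that edge, and g is the primitive vector in the direction x′ − x.

Thus, among such vectors g, at most one changes sign from − to + along the edge. By symmetry, at most one changes from + to −.

**Step 4: every path is long.** Take any edge path from a vertex with an outer normal minimizing Φ to a vertex with an outer normal maximizing Φ. Cut it into consecutive blocks. A block starting at x ends at the first later vertex x′ with |p(x′) − p(x)| ≥ ρ. The last block may be incomplete.

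Consider a complete block with n edges. Put a = p(x) and p′ = p(x′) = βa + v, with v ∈ a^⊥. Then ρ/2 ≤ |v| ≤ 2ρ and β = 1 − O(ρ²). Every vertex x″ of the block satisfies |c(x″) − a| ≤ 3ρ.

Let B′ be the set of points of B_a at distance at least ε from its relative boundary, and put U′ = B′ + [−r/2, r/2]a. For each vertex x″ of the block, (12) gives

$$U'+\varepsilon\mathbb B\subseteq U_a\subseteq U_{c(x'')}+\varepsilon\mathbb B.$$

Comparing support functions, U′ ⊆ U_{c(x″)}. So Step 3 applies to all g ∈ ℙ ∩ MU′ along the whole block.

Let n_+ count those g with a·g < 0 < p′·g, and let n_− count those with a·g > 0 > p′·g. Step 3 gives n ≥ max(n_+, n_−).

Write g/M = γ + ta with γ ∈ B′. The two conditions become −v·γ/β < t < 0 and 0 < t < −v·γ/β. For small ε, either one forces |t| ≤ r/2. The ellipsoids B_a form a compact family of nondegenerate ellipsoids, so B_a∖B′ has volume O(ε). By (4), for large k and uniformly over all blocks,

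$$n_\pm=M^d\Big(\frac1\zeta\int_{B_a}(\pm v\cdot\gamma)_+\,d\gamma+O(\varepsilon\rho)\Big).$$

Subtracting these and using Lemma 7,

$$n\ge n_+-n_-=M^d\big(v\cdot\nabla\Phi(a)+O(\varepsilon\rho)\big)=M^d\big(\Phi(p')-\Phi(a)+O(\varepsilon\rho)\big).$$

By compactness, ∫_{B_a}|v·γ| dγ is at least a fixed positive multiple of |v|. So for small ε we also have n ≥ (n_+ + n_−)/2 ≥ μ′ρM^d, with μ′ > 0 independent of ε and ρ. This absorbs the error term, and we get

$$(1+O(\varepsilon))\,n\ge M^d\big(\Phi(p')-\Phi(a)\big).$$

Sum over the complete blocks. The right side telescopes. The incomplete block and the choice of p at the two ends change the total increment of Φ by O(ρ). Hence the path has at least

$$(1-O(\varepsilon))\,M^d\big(\max\Phi-\min\Phi-O(\varepsilon)\big)$$

edges. Letting k → ∞ and then ε → 0 proves (10). This completes the proof of Theorem 1. ∎

## 7. The cube: proof of Theorem 2

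**(a)** For a ball of radius 1/2, the metric (2) is 2^{−2α} times the round metric. So λ_d ≥ κ_d π 2^{−α}. By (1) and (3),

$$\Big(\frac{\lambda_d}{z_d}\Big)^{d+1}\ge T_d:=\frac{\pi^{d+1}\,\omega_{d-1}\,d!}{2^{2d-1}(d+2)^{(d+2)/2}}.$$

We have

$$T_3=\frac{3\pi^5}{400\sqrt5}>1.02,\qquad T_4=\frac{\pi^6}{864}>1.11.$$

Using ω_{d+1}/ω_{d−1} = 2π/(d+1) and the monotonicity of (1 − 1/m)^m,

$$\frac{T_{d+2}}{T_d}=\frac{\pi^3}8\Big(1-\frac2{d+4}\Big)^{(d+4)/2}\ge\frac{\pi^3}8\Big(\frac23\Big)^3>1.$$

So T_d > 1 for all d ≥ 3.

**(b)** The bound λ_d ≤ Cd follows from the last sentence of Theorem 3. By Stirling's formula, z_d → 2e and κ_d → √(2πe). It therefore suffices to prove A([0,1]^d) ≥ (d−1)/8.

Put n = d−1 and q(y) = −Σ_i log(1 − y_i²) for y ∈ (−1,1)^n. Consider

$$K=\{(y,t):\ t^2+e^{q(y)-n}\le1\}\subset[-1,1]^d.$$

This set is compact with nonempty interior, and its defining function has positive definite Hessian. So K is a smooth body.

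On the graph of a convex function f, Blaschke's metric is (det ∇²f)^{−1/(n+2)} ∇²f. The lower half of ∂K is the graph of f = ψ∘q over {q < n}, where ψ(q) = −(1 − e^{q−n})^{1/2}. Direct differentiation gives ψ′ ≥ e^{q−n}/2 and β := ψ″/ψ′ ≥ 1. It also gives

$$\nabla^2f=\psi'\big(\nabla^2q+\beta\,\nabla q\,\nabla q^{\mathsf T}\big),$$

$$\det\nabla^2q=\prod_i\frac{2(1+y_i^2)}{(1-y_i^2)^2}\le4^ne^{2q},\qquad\nabla q\cdot(\nabla^2q)^{-1}\nabla q=\sum_i\frac{2y_i^2}{1+y_i^2}\le n.$$

Hence det ∇²f ≤ (ψ′)^n 4^n e^{2q} β(n+1), while ∇²f ⪰ ψ′β ∇q∇q^T. So the metric is at least

$$\Big(\frac{(\psi')^2\beta^{\,n+1}}{4^n(n+1)e^{2q}}\Big)^{1/(n+2)}dq^2\ \ge\ \big(4^{n+1}(n+1)e^{2n}\big)^{-1/(n+2)}dq^2\ \ge\ \frac{dq^2}{8e^2}\ \ge\ \frac{dq^2}{64}.$$

By symmetry, the same bound holds on the upper half.

A curve in ∂K joining the two points with y = 0 starts and ends at q = 0, and it must meet the equator q = n. Its length is therefore at least 2n/8. Scaling K by 1/2 multiplies lengths by 2^{−α} ≥ 1/2. Thus A([0,1]^d) ≥ n/8. ∎
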